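# A sharp form of Quillen's conjecture at the prime 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a finite group $G$, write $\mathcal A_2(G)$ for the poset of its nontrivial elementary abelian $2$-subgroups. Quillen's conjecture at the prime $2$, whose proof was completed in a recent preprint, says that this poset has non-zero reduced rational homology when $O_2(G)=1$. We prove that the homology then has dimension at least the order of a Sylow $2$-subgroup of $G$. The Steinberg modules in characteristic $2$ show that this is best possible. Our argument does not assume the conjecture.

## 1. Introduction

Brown [Br] proved that the reduced Euler characteristic of the poset of nontrivial $p$-subgroups of a finite group $G$ is divisible by $|G|_p$. Quillen [Q] replaced this poset by the homotopy equivalent subposet $\mathcal A_p(G)$ of elementary abelian subgroups. For a group of Lie type in characteristic $p$, he identified its homology with the Steinberg module, which has dimension $|G|_p$. He also showed that $\mathcal A_p(G)$ is contractible if $O_p(G)\neq1$, and conjectured the converse.

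The conjecture is usually studied in the stronger form that $O_p(G)=1$ implies $\widetilde H_*(\mathcal A_p(G);\mathbb Q)\ne0$. Quillen settled the solvable case, and Aschbacher and Kleidman [AK] the almost simple case. For odd primes it follows from work of Aschbacher and Smith [AS], Piterman and Smith [PS2] and Díaz Ramos [DR]. At $p=2$, Piterman established the Quillen dimension property for almost all $2$-extensions of exceptional groups in odd characteristic [P2], and later eliminated components of characteristic $2$ [P4]. The remaining classical components are treated in a preprint of OpenAI [OAI].

For a general group, these results assert the existence of one non-zero class. We show that at $p=2$ there is always as much homology as in a Steinberg module. Put
$$h(G)=\sum_{i\ge-1}\dim\widetilde H_i(\mathcal A_2(G);\mathbb Q).$$

**Theorem 1.1.** *If $G$ is a finite group with $O_2(G)=1$, then $h(G)\ge|G|_2$.*

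Equality holds for the simple groups of Lie type in characteristic $2$ and their direct products. Brown's congruence gives the inequality only when the Euler characteristic is known not to vanish. Top-degree homology does not suffice either. For $\mathrm{PSL}_3(2)\wr C_2$, the highest non-zero homology group has dimension $64$, while $|G|_2=128$.

By the universal coefficient theorem we obtain:

**Corollary 1.2.** *Either $\mathcal A_2(G)$ is contractible, or its reduced homology over every field has dimension at least $|G|_2$. In particular, the groups whose poset has a given non-contractible homotopy type have only finitely many Sylow $2$-subgroups up to isomorphism.*

We study the minimal normal subgroups of a minimal counterexample, using the classification of the finite simple groups. The main difficulty is that the bound must also account for $2$-elements which permute components or induce outer automorphisms, even when they create no new homology. We handle these by induction on suitable stabilisers.

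Simple groups with at most one involution in their outer automorphism group are treated together, without computing their homology. Most other simple groups require large spaces of cycles. We are then left with components of characteristic $3$ and normal $r$-subgroups for Fermat primes $r$. There we conclude by replacing $r$ with $2-r$ in an Euler characteristic.

Several ingredients come from earlier work.

- Propagating homology from a maximal configuration goes back to [AS] and [P1].
- Our filtrations extend the exact sequence of [SW], and the maps in Section 5.4 are related to those of [PS1].
- Fixed-point congruences are used in [AK, AS, P3].
- The qualitative version of Section 5.3 is the main result of [P4].
- Counting frame cycles through Lie superalgebras, and adjoining outer automorphisms by counting completions, are methods of [OAI]. We prove the versions that we need.

Section 2 sets up a chain complex, and Section 3 gives tools to produce homology in it. Section 4 concerns simple groups, and Section 5 proves Theorem 1.1.

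## 2. Preliminaries

From now on homology has complex coefficients. An *elementary* group is an elementary abelian $2$-group, possibly trivial. For $E$ elementary of rank $m$, let $\mu(E)=(-1)^m2^{\binom m2}$. Put $e(G)=\sum_{E\le G}\mu(E)$, which is minus the reduced Euler characteristic of $\mathcal A_2(G)$.

Our reference for groups of Lie type is [GLS]. We count the Tits group as sporadic. We regard $\mathrm{Alt}_5$, $\mathrm{Alt}_6$, $G_2(2)'$ and ${}^2G_2(3)'$ as $\mathrm{PSL}_2(4)$, $\mathrm{PSL}_2(9)$, $\mathrm{PSU}_3(3)$ and $\mathrm{PSL}_2(8)$.

**Proposition 2.1.** *The following hold.*

1. [Q] *If $O_2(G)\ne1$ then $h(G)=0$. The poset of a direct product is naturally homotopy equivalent to the join of the posets of the factors.*
2. [Br] *$|G|_2$ divides $e(G)$. Hence $h(G)\ge|G|_2$ if $e(G)\neq0$.*
3. [P2, Lemma 3.2] *If $N\trianglelefteq G$ has odd order, then $h(G)\ge h(G/N)$.*
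4. [Sy] *If $|G|$ is even, then $G$ fixes no non-zero vector of $\widetilde H_*(\mathcal A_2(G))$.*
5. [PW] *If $V\trianglelefteq G$ is abelian of odd order, then*
$$h(G)=\sum_{\bar A}h(VA)\,\dim\widetilde H_*(\mathcal A_2(G/V)_{>\bar A}),$$
*where $\bar A=VA/V$ runs over the elementary subgroups of $G/V$.*
6. [GLS, 2.6.7 and 3.1.4] *If $L$ is simple of Lie type in odd characteristic $r$, then a Sylow $r$-subgroup of $L$ normalises no nontrivial $2$-subgroup of $\operatorname{Aut}(L)$.*

For a basis $x_1,\dots,x_m$ of an elementary group $E$, define the chain
$$x_1\cdots x_m=\sum_{w\in\mathrm{Sym}_m}\operatorname{sgn}(w)\,[\langle x_{w1}\rangle<\langle x_{w1},x_{w2}\rangle<\dots<E].$$
Let $\mathrm{St}(E)$ be the span of these symbols, placed in degree $m$, with $\mathrm{St}(1)=\mathbb C$. The boundary deletes the $x_i$ with alternating signs. By the Solomon–Tits theorem, $\dim\mathrm{St}(E)=2^{\binom m2}$ and the complex
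$$\mathsf C(G)=\bigoplus_{E\le G}\mathrm{St}(E)$$
computes the reduced homology of $\mathcal A_2(G)$, shifted by one. We write $H(G)$ for its homology.

The complex $\mathsf C(E)$ is the Orlik–Solomon algebra of the projective geometry of $E$ (see [OT]). Thus commuting symbols can be multiplied, dependent products vanish, and $\partial$ satisfies the Leibniz rule. For $y\in\mathrm{St}(E)$ and $1\ne x\in E$ we get $y=x\,\partial y$. Consequently:
$$\text{if }0\ne y\in\mathrm{St}(E),\text{ the hyperplanes occurring in }\partial y\text{ intersect trivially.}\tag{2.1}$$

Let $E_0\le E$. The Solomon–Tits basis for a flag through $E_0$ shows that the spaces $\mathrm{St}(D)\,\mathrm{St}(E_0)$ span $\mathrm{St}(E)$, where $D$ runs over the complements to $E_0$. Comparing dimensions, the sum is direct. So for $K\trianglelefteq G$,
$$\mathsf C(G)=\bigoplus_{D\cap K=1}\mathrm{St}(D)\otimes\mathsf C(C_K(D)).\tag{2.2}$$
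We call these summands the *$K$-columns*. An elementary subgroup $D$ is *$K$-admissible* if $D\cap K=1$ and $O_2(C_K(D))=1$.

**Lemma 2.2.** *If $R_1\le R$ are $2$-groups acting on $K$ and $O_2(C_K(R_1))\ne1$, then $O_2(C_K(R))\neq1$. The admissible columns in (2.2) form a subcomplex with homology $H(G)$. In particular, $h(G)=h(K)$ if no subgroup of order $2$ is $K$-admissible.*

*Proof.* For the first assertion we may assume that $R_1\trianglelefteq R$. Then $R$ has nontrivial fixed points on $O_2(C_K(R_1))$, and these form a normal subgroup of $C_K(R)$. So admissibility passes to subgroups. The other columns are acyclic. ∎

We may replace the complexes $\mathsf C(C_K(D))$ in (2.2) by naturally quasi-isomorphic ones. For example, $\mathcal A_2(C_K(D))\subseteq\mathcal A_2(K)^D$ is a homotopy equivalence, with inverse $E\mapsto C_E(D)$. So if $\mathcal A_2(K)$ is equivariantly equivalent to a space $\Delta$, we may use the shifted augmented singular chains of $\Delta^D$.

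## 3. Tools to produce homology

Let $N\trianglelefteq X$, and let $\mathcal U\subseteq\mathcal A_2(N)\cup\{1\}$ be non-empty and upward closed. Let $\mathsf Q(X)$ be the quotient of $\mathsf C(X)$ formed by the $\mathrm{St}(E)$ with $E\cap N\in\mathcal U$ and $NE=X$. Define
$$\kappa(X)=\operatorname{rank}\bigl(H(X)\to H_*(\mathsf Q(X))\bigr).$$
If all members of $\mathcal U$ have the same rank, then $\mathsf Q(X)$ lies in one degree. In that case $\kappa(X)$ is at least the dimension of the space of cycles supported on these subgroups $E$.

**Lemma 3.1.** *Let $N\le G$ have odd order or trivial centre, and put $M=N_G(N)$ and $K=C_G(N)$. Assume that $O_2(K)=1$ and that $C_G(U)\le M$ for all $U\in\mathcal U$. Among the $K$-admissible $D\le M$ with $D\cap N\in\mathcal U$, choose one for which $X=ND$ has the largest order. Then*
$$h(G)\ge|M:N_M(X)|\;\kappa(X)\;h(C_K(D)).$$
*If $Z(N)=1$, then $ND'\cap K=1$ for every $K$-admissible $D'\le M$.*

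*Proof.* Suppose that $Z(N)=1$ and that $nk\in D'$, with $n\in N$ and $k\in K$. Then $k^2=1$ and $k\in Z(C_K(D'))$, so $k=1$. This proves the last assertion. If instead $|N|$ is odd, then $X\cap K$ has odd order. In both cases every elementary $E\le X$ is admissible, since $C_K(E)=C_K(D\cap NE)$.

Every elementary $E\le G$ with $E\cap N\in\mathcal U$ lies in $M$. Hence $\mathsf C(G)$ maps onto the quotient of $\mathsf C(M)$ formed by the $K$-columns of those $D'$ with $D'\cap N\in\mathcal U$. The admissible columns compute the homology of this quotient. By maximality, they map onto
$$\bigoplus_{X'}\mathsf Q(X')\otimes\mathsf C(C_K(X')),$$
where $X'$ runs over the subgroups $ND'$ of order $|X|$ that arise. If $z$ and $y$ are cycles of $X'$ and $C_K(X')$, then $zy$ is a cycle of $G$ which maps to $z\otimes y$. Every conjugate of $X$ under the stabiliser of $\mathcal U$ therefore contributes $\kappa(X)h(C_K(D))$. ∎

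Here and below, if $\mathcal U$ is not $M$-invariant, the index in Lemma 3.1 is to be taken in the stabiliser of $\mathcal U$ in $M$. This stabiliser always contains $K$.

**Lemma 3.2.** *Let $I=\operatorname{Ind}_C^XS$ be an induced module.*

1. *A non-zero vector supported on at most $s$ of the $|X:C|$ summands generates a submodule of dimension at least $|X:C|/s$.*
2. *Let $S$ be irreducible, let $0\ne v\in S$, and let $T\le X$ satisfy $T\cap C=1$. Put $e_T=|T|^{-1}\sum_{t\in T}t$. Then $(1-e_T)v$ generates a submodule of dimension at least $(1-1/|T|)\dim I$.*

*Proof.* For (1), the supports of a basis consisting of translates cover all the summands.

For (2), choose an invariant inner product with orthogonal summands. Let $P_u$ be the operator of the form $w\mapsto\sum_g|\langle gu,w\rangle|^2$. It has trace $|X|\,\|u\|^2$, and its image is the submodule generated by $u$. By Schur's lemma, $P_v$ is scalar. Take $u=(1-e_T)v$. Then $P_u\le P_v$, because $1-e_T$ acts as an orthogonal projection on functions on $X$. Finally, $\|u\|^2=(1-1/|T|)\|v\|^2$, and we compare traces. ∎

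By a *space* we mean a finite vector space of odd characteristic, with either no form or a nondegenerate Hermitian or symmetric form. Decompositions are direct, and orthogonal if there is a form. A *frame* is a decomposition into lines. In the symmetric case we may also choose to allow only lines spanned by vectors of square norm.

Let $F$ be a frame of an $n$-dimensional space $V$, and let $A_F\cong2^{n-1}$ be its group of sign changes modulo $\pm1$. An ordering of $F$ gives a symbol $t_1\cdots t_{n-1}$, where $t_i$ changes the first $i$ signs. Let $Y_F\le\mathrm{St}(A_F)$ be the span of these symbols. They only involve subgroups defined by partitions of $F$. So $Y_F$ embeds in the top homology of the partition lattice, and $\dim Y_F\le(n-1)!$. Let $Z(V)$ be the space of cycles in $\bigoplus_FY_F$.

**Proposition 3.3** (cf. [OAI]). *Suppose that every plane which has a frame has at least two. If $V$ has dimension $n\ge2$ and $\nu$ frames, then*
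$$\dim Z(V)\ge2^{1-n}(n-1)!\,\nu.$$

The hypothesis holds if the field has at least $5$ elements. If only square lines are allowed, it holds from $7$ elements on.

*Proof.* We work with functors from spaces and isometries to complex vector spaces. The tensor product is
$$(P\otimes P')(V)=\bigoplus_{V=W\oplus W'}P(W)\otimes P'(W'),$$
and its symmetry carries the sign $(-1)^{\dim W\dim W'}$.

Let $\mathsf X$ be $\mathbb C$ on allowed lines and $0$ elsewhere. Its tensor algebra has the ordered frames as a basis. Let $R\le\mathsf X\otimes\mathsf X$ be spanned on each plane by the sum of its ordered frames, which is a sum of brackets $\ell\ell'+\ell'\ell$. Let $\mathfrak g$ be the Lie algebra with generators $\mathsf X$ and relations $R$, and let $U$ be its enveloping algebra. The Poincaré–Birkhoff–Witt theorem holds in this category [DM, §1.3.7], so $\operatorname{gr}U=\operatorname{Sym}\mathfrak g$.

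We first show that $\dim Z(V)\ge\dim\mathfrak g(V)$. For $f\in U(V)^*$, put
$$\zeta(f)=\sum f(\ell_1\cdots\ell_n)\,t_1\cdots t_{n-1},$$
summing over ordered frames. This is a cycle, because deleting $t_i$ amounts to merging $\ell_i$ and $\ell_{i+1}$.

Fix an ordered frame, and take the successive boundary components which merge $\ell_1$ with $\ell_2$, then with $\ell_3$, and so on. An ordering of the frame survives exactly when each $\{\ell_1,\dots,\ell_k\}$ is an interval in it. Its sign is the product of the $(-1)^k$ over those $\ell_k$ which are added on the left. These are the terms and signs of $[\cdots[\ell_1,\ell_2],\dots,\ell_n]$. So $\zeta(f)=0$ forces $f$ to vanish on $\mathfrak g(V)$, as required.

Let $M=\ker(U\otimes\mathsf X\to U)$, a quotient of the $U$-module $U\otimes R$. Write $u,g,m,x,r$ for the dimension functions of $U,\mathfrak g,M,\mathsf X,R$, and multiply them by convolution. Multiplication by $\dim V$ is a derivation $\theta$. With $\rho=\theta g$, we have
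$$\theta u=\rho u,\qquad m=ux-u+1,\qquad m\le ur.$$

Choose a basis of $\operatorname{gr}M(V)$ consisting of monomials $y_1\cdots y_k\cdot y$, with $y_j\in\mathfrak g(W_j)$ and $y$ in $R$. In each of them $\sum\dim W_j=n-2$. At most $g(W)m(W')$ of them have $W$ as some $W_j$ and $W'$ as the sum of the other blocks. Hence $\theta m-2m\le\rho m$. On the other hand, $\theta m=\rho(m-1)+ux$. Therefore
$$\rho\ge ux-2m.$$

We claim that $m\le\frac{n-1}{2n}ux$ in dimension $n\ge1$, or equivalently that $u\ge\frac{n+1}{2n}ux$. This is clear for $n=1$. The hypothesis says that $x^2\ge4r$, so by induction
$$ux\ge\frac n{2(n-1)}\,ux^2\ge\frac{2n}{n-1}\,m.$$
This proves the claim. Iterating it gives $ux\ge2^{1-n}n\cdot n!\,\nu$ on $V$. Thus $n\,g(V)\ge(ux)(V)/n\ge2^{1-n}n!\,\nu$. ∎

The *annihilator* of a group of sign changes consists of the subsets of $F$ on which every element changes an even number of signs.

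**Lemma 3.4.** *Let $D$ be a group of sign changes containing $-1$. Suppose that either $n\ge3$ and the annihilator is trivial, or $n\ge6$ and the annihilator lies in $\{\emptyset,I,F\setminus I,F\}$ for some $I$. Then a collineation or correlation which centralises $D/\{\pm1\}$ centralises $D$.*

*Proof.* Otherwise multiplication by a nontrivial character of $D$ permutes the characters occurring in $V$, preserving multiplicities. At most one eigenspace is not a line, so all are lines. They are matched in pairs, and the union of any two pairs belongs to the annihilator. This contradicts either hypothesis. ∎

## 4. Simple groups are balanced or ample

**Definition 4.1.** A nonabelian simple group $L$ is *balanced* if:

1. $\operatorname{Out}(L)$ has at most one involution;
2. $\mathcal A_2(L)$ is connected;
3. $e(L)\ne0$ and $e(\operatorname{Aut}(L))\ne0$;
4. $|L:C_L(t)|_{2'}\ge2|\operatorname{Out}(L)|_2$ for every involution $t\in\operatorname{Aut}(L)\setminus L$.

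A simple group $L$ of Lie type in odd characteristic is *ample* if, for some non-empty upward closed $\mathcal U\subseteq\mathcal A_2(L)$,
$$\kappa(LE)\ge\omega(L):=2|\operatorname{Aut}(L)|_2$$
whenever $E\le\operatorname{Aut}(L)$ is elementary and $E\cap L\in\mathcal U$.

**Theorem 4.2.** *A nonabelian simple group which is not of Lie type in characteristic $2$ or $3$ is balanced or ample.*

This follows from the classification and Propositions 4.3–4.6, where $\mathrm{PSp}_4(q)$ and $\mathrm{PSL}^\pm_4(q)$ appear as orthogonal groups.

Throughout, $q=r^f$ with $r\ge5$ prime, and $q_0=\sqrt q$ if $q$ is a square. Let $l$ and $\mathcal W$ be the rank and Weyl group of the algebraic group. A Sylow $2$-subgroup of $\operatorname{Inndiag}(L)$ normalises a maximal torus, so
$$\omega(L)\le4f(q+1)^l|\mathcal W|_2\le2f(4q+4)^l.\tag{4.1}$$

### 4.1. The balanced cases

**Proposition 4.3.** *The following groups are balanced: the sporadic groups; $\mathrm{Alt}_n$ for $n\ge7$; $G_2(q)$, $F_4(q)$, $E_8(q)$ and ${}^3D_4(q)$; and, if $q$ is not a square, $\mathrm{PSL}_2(q)$ with $q\ne5$, $\Omega_{2l+1}(q)$, $\mathrm{PSp}_{2l}(q)$ with $l\ge2$, and $E_7(q)$.*

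*Proof.* Condition (1) is standard, and (2) is Bender's theorem [P2, Theorem 3.8].

For the groups of Lie type, Proposition 2.1(6) shows that both Euler characteristics in (3) are $1$ modulo $r$, and that $r$ divides $|L:C_L(t)|$. This gives (4) when $|\operatorname{Out}(L)|_2\le2$. Otherwise $t$ is a field involution and $q$ divides the index, which again suffices.

For a sporadic group, the same argument applies with the prime $r$ in the table. The lists of maximal subgroups in [At] show that a Sylow $r$-subgroup lies in no $2$-local subgroup of $\operatorname{Aut}(L)$.

| $r$ | $L$ | $r$ | $L$ |
|---|---|---|---|
| 5 | $J_2$, $McL$ | 19 | $J_1$, $J_3$, $HN$, $Th$ |
| 7 | $Co_1$ | 23 | $M_{23}$, $M_{24}$, $Co_2$, $Co_3$ |
| 11 | $M_{11}$, $M_{12}$, $M_{22}$, $HS$ | 29 | $Ru$, $Fi_{24}'$ |
| 13 | $Suz$, $Fi_{22}$, ${}^2F_4(2)'$ | 31; 37 | $O'N$; $J_4$ |
| 17 | $He$, $Fi_{23}$ | 47; 59; 67 | $B$; $M$; $Ly$ |

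For $\mathrm{Alt}_n$, the index in (4) is $\binom n{2k}(2k-1)!!$ with $k$ odd, and its odd part is at least $5$. Let $e_n$ denote either $e(\mathrm{Alt}_n)$ or $e(\mathrm{Sym}_n)$, and let $x$ be a cycle of odd prime length $s\le n$. An elementary subgroup normalised by $x$ either fixes the support of $x$ pointwise, or has an orbit containing that support.

In the second case $x$ acts affinely on the orbit, so $s=2^j-2^i$. Thus $s$ is a Mersenne prime and the orbit has exactly one further point. By symmetry, such subgroups contribute a multiple of $n-s$. Hence $e_n\equiv e_{n-s}\pmod s$ if $s\mid n$ or if $s$ is not a Mersenne prime.

If $n$ has an odd prime divisor $s$, then $e_n\equiv e_0=1$. If $n=2^k$, take a prime $s\mid n-3$. It is not a Mersenne prime, since no power of $2$ is $3$ modulo $2^j-1$ for $j\ge2$. So $e_n\equiv e_3\in\{1,-2\}$. In both cases $e_n\ne0$. ∎

### 4.2. Cases $\mathrm{PSL}_n(q)$ and $\mathrm{PSU}_n(q)$

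**Proposition 4.4.** *$L=\mathrm{PSL}_n^\pm(q)$ is ample for $n=3$ and for $n\ge5$.*

*Proof.* Let $\mathcal U$ consist of the groups $A_F\cap L$, for $F$ a frame of the natural module $V$. Each is either $A_F$ or, only for even $n$, the group of even sign changes. By Lemma 3.4, an elementary overgroup $E$ centralises $A_F$ and meets $\operatorname{Inndiag}(L)$ inside $A_F$. So $\mathcal U$ is upward closed. Write $E=(E\cap A_F)\times B$, with $|B|\le4$.

Suppose first that $A_F\le E$. We show that
$$\kappa(LE)\ge2^{1-n}(n-1)!\,\nu=\frac{|\mathrm{GL}_n^\pm(q)|}{2^{n-1}n\,(q\mp1)^n}.\tag{4.2}$$
For $B=1$ this is Proposition 3.3. Otherwise choose a basis $(b_i)$ of $B$, consisting of a field and a graph-field involution if $|B|=4$.

Consider the tuples $\mathbf b=(b_i')$ of commuting involutions with $b_i'\in Lb_i$. Call a frame *compatible* with $\mathbf b$ if its group is centralised by $\mathbf b$. If such frames exist, they are the frames of an $n$-dimensional space $V_{\mathbf b}$. This space is:

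- linear over $\mathbb F_{q_0}$ for a field involution;
- unitary for a graph-field involution;
- orthogonal over $\mathbb F_q$ for a graph involution;
- orthogonal over $\mathbb F_{q_0}$ if $|B|=4$.

Let $P$ be the number of compatible pairs $(F,\mathbf b)$. The chains $\sum_{\mathbf b}(\prod b_i')\,z_{\mathbf b}$ with $z_{\mathbf b}\in Z(V_{\mathbf b})$ form a space of dimension at least $2^{1-n}(n-1)!\,P$.

In a compatible pair, we may multiply $b_i'$ by any element of $L$ that is diagonal in $F$, inverted by $b_i'$, and centralised by the other entry. These include the diagonal matrices of determinant $1$ whose entries are $s$-th roots of unity. Here $s=q\mp1$, $q_0+1$ or $q_0-1$ for a graph, field or graph-field involution respectively. So there are at least $s^{n-1}/(n,s)\ge3\cdot2^{n-1}$ choices for $b_i'$ when the other data are fixed.

The vanishing of the boundary term without $b_i'$ therefore imposes at most $(n-1)!\,P/(3\cdot2^{n-1})$ linear conditions. There are at most two such terms, so $\kappa(LE)\ge2^{1-n}(n-1)!\,P/3$. Since $L$ is transitive on frames, $P\ge3\nu$. This proves (4.2).

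If $A_F\not\le E$, then $n\ge6$ is even. Let $V'$ be the sum of $n-1$ lines of $F$. Then $E\cap A_F$ is a frame group of $\mathrm{SL}^\pm(V')$, and the same argument in $\mathrm{SL}^\pm(V')B$ gives (4.2) with $n-1$ in place of $n$.

These bounds exceed $4f(2q+2)^{n-1}\ge\omega(L)$. The tightest case is $\mathrm{PSU}_3(5)$, where $875>576$. ∎

### 4.3. Case $\mathrm P\Omega_n^\epsilon(q)$

**Proposition 4.5.** *Let $V$ be orthogonal of dimension $n\ge5$, with $n$ even or $q\ge7$. Then $L=\mathrm P\Omega(V)$ is ample.*

*Proof.* A nondegenerate line has *type* $0$ if it contains a vector of non-zero square norm, and type $1$ otherwise. A frame is *pure* if its lines have the same type, and *mixed* otherwise. Determinant and spinor norm give a homomorphism $\pi:\mathrm O(V)\to\mathbb F_2^2$ with kernel $\Omega(V)$. It sends a reflection in a line of type $i$ to the basis vector $\varepsilon_i$.

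Lemma 3.4 applies to every member $U$ of the sets $\mathcal U$ below. If $n=8$, then $U$ contains a change of exactly two signs, whose class is not fixed by triality. So in all cases the centraliser of $U$ in $\operatorname{Aut}(L)$ consists of semilinear similarities preserving its eigenspaces. Some eigenspace is a line, so the linear ones lie in $\mathrm{PO}(V)$. Moreover, an elementary overgroup of $U$ in $\mathrm{PO}(V)$ lies in the group of a frame refining the eigenspace decomposition.

*Case 1: $q\ge7$ and $V$ has a pure frame.* After scaling the form we allow only lines of type $0$. Let $\mathcal U$ consist of the groups $A_F\cap L$. These are maximal in $\mathcal A_2(L)$.

Let $E\ge A_F\cap L$. If $A_F\le E$, put $V'=V$ and $L'=LA_F$. Otherwise $n$ is even; let $V'$ be the sum of $n-1$ lines of $F$, and put $L'=\Omega(V')$. In both cases $E\cap A_F$ is a frame group of $V'$. Here $m=\dim V'\ge5$, and $V'$ has $\nu=|\mathrm O(V')|/(2^mm!)$ allowed frames. If $E\le A_F$, then $\kappa(LE)\ge2^{1-m}(m-1)!\,\nu$.

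Otherwise $E=(E\cap A_F)\times\langle b\rangle$, with $b$ a semilinear involution. Since $[\mathrm O(V'),b]\le\Omega(V')$, every allowed frame is compatible with at least $2^{m-1}$ involutions $b'\in L'b$. The frames compatible with $b'$ are all the frames of an orthogonal space $V_{b'}$ over $\mathbb F_{q_0}$. Hence
$$\dim\bigoplus_{b'}Z(V_{b'})\ge(m-1)!\,\nu.$$
The chain $\sum b'z_{b'}$ is a cycle whenever $\sum z_{b'}=0$ in $Z(V')$.

We can choose at least $\nu/(m^2q)$ frames, no two of which differ only inside a plane. The boundary is injective on the sum of their spaces $Y_F$. So $\dim Z(V')\le(m-1)!\,\nu-\nu/(m^2q)$, and $\kappa(LE)\ge\nu/(m^2q)$.

Now $|\mathrm O(V')|\ge q^{m(m-1)/2}$ and $l\le(m+1)/2$, so both bounds exceed (4.1). The tightest cases have $m=5$. For $q=7$ we get more than $10^5>2\cdot32^3$, and for $q=25$ with $b$ present we get more than $3\cdot10^7>4\cdot104^3$.

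*Case 2: $n$ is even, and either $q=5$ or $V$ has no pure frame.* Now allow all lines. Let $\mathcal U$ consist of all the $A_F\cap L$, together with their subgroups of index $2$ when $F$ is pure. If pure frames exist, then $A_F\cap L$ has rank $n-2$ for pure $F$ and rank $n-3$ for mixed $F$. Otherwise it always has rank $n-2$. So $\mathcal U$ is upward closed.

A properly semilinear involution fixing every line of a frame forces the frame to be pure, since elements of $\mathbb F_{q_0}$ are squares in $\mathbb F_q$. Thus $X=LE$ equals $\pi^{-1}(S)/\{\pm1\}$ for some $S\le\mathbb F_2^2$ containing $\pi(-1)$.

Choose $2-\dim S$ orthogonal lines whose reflections give a basis of $\mathbb F_2^2/S$. Let $V'$ be their orthogonal complement, of dimension $m$. Every element of $\mathrm O(V')$ extends uniquely, by signs on the chosen lines, to an element of $\pi^{-1}(S)$. This embeds $\mathrm{PO}(V')$ in $X$. It sends frame groups to the groups $A_F\cap X$, where $F$ contains the chosen lines.

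We claim that $Z(V')$ injects into $H_*(\mathsf Q(X))$. Every $A_F\cap X$ with $F$ mixed occurs in $\mathsf Q(X)$, so the claim is clear if there are no pure frames.

Assume then that $q=5$. A plane has at most one pure frame of each type. So for pure $F$, a hyperplane of $A_F\cap X$ lies in the group of no other pure frame. By (2.1), a non-zero $z\in Z(V')$ must involve a mixed frame, and it is therefore non-zero in $\mathsf Q(X)$.

Suppose that $z=\partial y$ in $\mathsf Q(X)$. Comparing ranks, $y=\sum y_F$ with $y_F\in\mathrm{St}(A_F\cap X)$, where $F$ is pure of some type $i$ and $S\le\langle\varepsilon_i\rangle$. For such an $F$, one of the chosen lines, say $\ell$, has the other type.

Every hyperplane $E'$ of $A_F\cap X$, except possibly $A_F\cap L$, occurs in $\mathsf Q(X)$. If such an $E'$ occurs in $\partial y_F$, then it occurs in $z$, and so it stabilises $\ell$. Then $\ell$ lies in the sum of two lines of $F$ on which $E'$ has equal signs. This determines $E'$. Hence $\partial y_F$ involves at most two hyperplanes, and $y_F=0$ by (2.1). The claim follows.

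The space $V'$ has $|\mathrm O(V')|/2$ ordered frames, so $\kappa(X)\ge|\mathrm O(V')|/(2^mm)$. For $m\ge5$ this exceeds (4.1). The tightest case is $5^{10}/160>2\cdot24^3$.

It remains to treat $m=4$. Here $X=L=\mathrm{PSL}_4(5)$ and $\omega(L)=2^{11}$. Every member of $\mathcal U$ now lies in the group of a unique pure frame, so $\mathsf Q(L)$ is a direct sum indexed by the pure frames. The group $\mathrm O(V)$ permutes transitively the $1259375$ pure frames of each type. A class coming from $Z(V')$ involves at most $|\mathrm O_4^-(5)|/(2^4\cdot3!)=325$ frames of each type. By Lemma 3.2(1), $\kappa(L)\ge3875>2^{11}$. ∎

### 4.4. Cases $\mathrm{PSL}_2(q)$, $\mathrm{PSp}_{2n}(q)$, $E_6^\pm(q)$ and $E_7(q)$

**Proposition 4.6.** *The groups $E_6^\pm(q)$ are ample. If $q$ is a square, so are $\mathrm{PSL}_2(q)$, $\mathrm{PSp}_{2n}(q)$ for $n\ge3$, and $E_7(q)$.*

*Proof.* The members of $\mathcal U$ will have equal rank and be self-centralising in $\operatorname{Inndiag}(L)$. Except for $E_6^\pm(q)$, it follows that $LE$ is $L$ or $L\langle\phi\rangle$, where $\phi$ is the standard field involution [GLS, 4.9.1].

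For $\mathrm{PSL}_2(q)$, take the four-subgroups. By the proof of [P2, Proposition 4.2], the spaces of top-degree cycles of $L$ and $L\langle\phi\rangle$ have dimensions at least
$$\tfrac1{12}(q-1)(q^2-5q-12)\quad\text{and}\quad\tfrac14(q_0-1)(q-1)(q_0^3-3q-4).$$
Both exceed $4f(q-1)\ge\omega(L)$.

For $\mathrm{PSp}_{2n}(q)$, a tensor decomposition gives a subgroup $\mathrm{PSL}_2(q)\times\mathrm{PO}(W)$, with $W$ orthogonal of dimension $n$ over $\mathbb F_{q_0}$. Take the conjugates of its subgroups $2^2\times A_F$. An element centralising such a subgroup preserves the $n$ planes given by $F$, by Lemma 3.4. On each plane it acts, up to sign, as the same element of the quaternion group. So these subgroups are self-centralising.

Multiply a top-degree cycle of $\mathrm{PSL}_2(q)$ or $\mathrm{PSL}_2(q)\langle\phi\rangle$ by a non-zero element of $Z(W)$. The product involves at most $q^{3+n^2/2}$ subgroups. Each has normaliser in $L$ of order at most $2^{(n+1)(n+2)}\le q^{n^2/2}$. Since $|L|\ge q^{2n^2+n}/4$, Lemma 3.2(1) gives
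$$\kappa(LE)\ge q^{n^2+n-3}/4\ge\omega(L).$$

For the exceptional groups we use the following facts about adjoint algebraic groups [Gr, LS]. In $E_6$ there is a subgroup $\mathrm{PGL}_3\times G_2$, whose factors are each other's centralisers, and each $2^3\le G_2$ has centraliser $\mathrm{PGL}_3\times2^3$. In $E_7$ there is a subgroup $\mathrm{PGL}_2\times\mathrm{PGL}_2\times G_2\le\mathrm{PGL}_2\times F_4$, whose subgroups $2^2\times2^2\times2^3$ are self-centralising. Also, $G_2(q')$ and $\mathrm{PGL}_2(q')$ have non-zero top-degree cycles for odd $q'\ge5$ [P2, Propositions 4.2 and 5.2].

For $E_7(q)$, take the conjugates of the subgroups $2^7$ of $\mathrm{PSL}_2(q)\times\mathrm{PGL}_2(q_0)\times G_2(q_0)$. Multiplying top-degree cycles, with $\phi$ attached to the first factor, gives $\kappa(LE)>0$.

For $E_6^\pm(q)$, take the conjugates of the subgroups $U\cong2^5$ of $\mathrm{PSL}_3^\pm(q)\times G_2(q)$. An overgroup $E=U\times B$ normalises both factors, and $B$ acts faithfully on the first by graph, field and graph-field automorphisms. Since $2^3$ is self-centralising in $G_2$, we can choose $B$ to centralise $G_2(q)$ or a subgroup $G_2(q_0)$. Multiplying a top-degree cycle of this group by a cycle from Proposition 4.4 gives $\kappa(LE)>0$.

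By Proposition 2.1(4), applied to the $L$-columns, $L$ fixes no non-zero vector of $H(LE)$. So $\kappa(LE)$ is at least the least degree of a nontrivial character of $L$. By [SZ], this is at least $q^9(q^2-1)$ for $E_6^\pm(q)$ and $q^{15}(q^2-1)$ for $E_7(q)$. These numbers exceed the bounds $2^9f(q+1)^6$ and $2^{12}f(q+1)^7$ in (4.1). ∎

## 5. The lower bound for arbitrary groups

Let $G$ be a counterexample to Theorem 1.1 of least order. Its Frattini subgroup has odd order, and $O_2(G/\Phi(G))=1$. So $\Phi(G)=1$ by Proposition 2.1(3), and $F^*(G)$ is the product of the minimal normal subgroups of $G$. We use minimality mainly through the following lemma.

**Lemma 5.1.** *Let $K\trianglelefteq\Gamma$, let $A\le\Gamma$ be $K$-admissible, and put $C=C_K(A)$. Let $Q_1\le N_\Gamma(A)$ be a $2$-subgroup with $|CQ_1|<|G|$. Suppose that $O_2(C_C(x))\ne1$ for every involution $x\in CQ_1\setminus K$. Then $h(C)\ge|Q_1|$.*

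*The condition on $x$ holds if $A$ has maximal rank among the $K$-admissible subgroups, $x$ centralises $A$, and $x\notin AK$.*

*Proof.* We have $CQ_1\cap K=C$, so $h(CQ_1)=h(C)$ by Lemma 2.2. This is non-zero by minimality. Hence $O_2(CQ_1)=1$, and $h(CQ_1)\ge|Q_1|$. The last assertion holds because $A\langle x\rangle$ meets $K$ trivially but is not admissible. ∎

### 5.1. Case of abelian normal subgroups

**Proposition 5.2.** *If $V$ is a minimal normal $r$-subgroup of $G$, then $r-1$ is a power of $2$.*

*Proof.* Let $K=C_G(V)$, and let $A$ be $K$-admissible of maximal rank. By minimality and Proposition 2.1(3), $O_2(G/V)=VR/V$ for a nontrivial $2$-group $R$. As $O_2(G)=1$, we have $K\cap VR=V$. For an involution $z\in R$ it follows that $K=VC_K(z)$, so $\langle z\rangle$ is admissible. Thus $A\ne1$.

Let $Q$ be a Sylow $2$-subgroup of $N_G(A)$. Let $\Lambda$ be the set of nontrivial characters $\lambda$ of $A$ with non-zero eigenspace $\hat V_\lambda$ on the character group $\hat V$. It generates the character group of $A$.

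Suppose that $\mathbb F_r^\times$ has a nontrivial subgroup $S$ of odd order. Then $S$ acts freely on the set of $Q$-orbits of non-zero vectors of $\hat V$.

A $2$-group of permutations admits a colouring with three colours and trivial stabiliser. Indeed, by induction, each iterated wreath product of $C_2$ has at least $\binom32=3$ regular orbits on colourings. Choose such a colouring $c:\Lambda\to S$ for the action of $Q$. Over each $Q$-orbit in $\Lambda$ fix a $Q$-orbit $\mathcal O$ of non-zero eigenvectors, and pick $\vartheta_\lambda\in\hat V_\lambda\cap c(\lambda)\mathcal O$.

Put $\vartheta=\sum\vartheta_\lambda$. Its stabiliser $Q_\vartheta$ fixes $\Lambda$ pointwise, and so centralises $A$. Also $K$ fixes $\vartheta$, while no nontrivial element of $A$ does. Lemma 5.1 gives $h(C_K(A))\ge|Q_\vartheta|$.

Let $a_1,\dots,a_m$ be a basis of $A$ dual to a subset of $\Lambda$. The character $\vartheta$ is trivial on $C_V(A)$, and nontrivial on the centraliser of any $m-1$ of the $a_i$. So $\sum_{v\in V}\vartheta(v)\,(a_1\cdots a_m)^v$ is a non-zero cycle. It is an eigenvector for $V$, and its $Q$-conjugates afford $|Q:Q_\vartheta|$ distinct characters. By Lemma 3.1 with $\mathcal U=\{1\}$,
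$$h(G)\ge|G:VN_G(A)|\,|Q:Q_\vartheta|\,|Q_\vartheta|\ge|G|_2,$$
a contradiction. ∎

In the next three subsections, $N=L_1\times\dots\times L_n$ is a minimal normal subgroup, with each $L_i$ isomorphic to a nonabelian simple group $L$. Let $G_0$ be the kernel of the action on the factors. Put
$$K=C_G(N),\quad\Gamma=G/N,\quad\Gamma_0=G_0/N,\quad\ell=|L|_2,\quad o=|\operatorname{Out}(L)|_2.$$
We identify $K$ with its image in $\Gamma$. For a set $J$ of indices, $N_J$ is the product of the corresponding factors.

### 5.2. Case of ample components

**Proposition 5.3.** *$L$ is not ample.*

*Proof.* Suppose that it is. Consider subgroups $H\le G$ with $O_2(H)=1$ and a given normal subgroup isomorphic to $L^k$, where $H\ne G$ if $k=0$. Let $H_0$ be the kernel on these $k$ factors. We prove by induction on $k$ that $h(H)\ge2^k|H_0|_2$. Since $|G:G_0|_2<2^n$, this gives a contradiction.

The case $k=0$ holds by minimality. Otherwise let $L$ be one of the factors, and put $K'=C_H(L)$. The group $O_2(K')$ centralises the other factors, so it lies in $O_2(C_H(L^k))=1$. Lemma 3.1 gives a subgroup $D$ such that $C=C_{K'}(D)$ satisfies $O_2(C)=1$ and
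$$h(H)\ge\omega(L)\,|K':C|\,h(C).$$

Suppose that $D$ centralises $k'$ of the other factors, and let $N''$ be the product of the remaining $k''=k-1-k'$. By induction, $h(C)\ge2^{k'}|C\cap H_0|_2$.

The index $|K'\cap H_0:C\cap H_0|$ is divisible by $|N'':C_{N''}(D)|$, whose odd part is at least $2^{k''}$. Indeed, a $D$-invariant factor contributes a multiple of the characteristic, by Proposition 2.1(6), and an orbit of $j>1$ factors contributes at least $|L|_{2'}^{j-1}$. Hence
$$h(H)\ge2^k|\operatorname{Aut}(L)|_2\,|K'\cap H_0|_2\ge2^k|H_0|_2.\qquad∎$$

### 5.3. Case of components in characteristic 2

**Proposition 5.4.** *$L$ is not of Lie type in characteristic $2$.*

*Proof.* Suppose that it is, and let $\bar A\le\Gamma$ be $K$-admissible of maximal rank. The standard field and graph automorphisms, together with the permutations of the factors, form a complement to $\operatorname{Inndiag}(N)$ in $\operatorname{Aut}(N)$. Since $\operatorname{Outdiag}(L)$ has odd order, we may choose the BN-pair so that $\bar A$ lifts to an elementary $A\le G$ acting by such automorphisms. We apply Lemma 3.1 to $X=NA$, with $\mathcal U=\mathcal A_2(N)\cup\{1\}$.

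The poset $\mathcal A_2(N)$ is equivariantly equivalent to the building $\Delta$ [Q, TW]. The standard apartment $\Sigma$ is the unit sphere of a Euclidean space $W$, on which $A$ acts orthogonally. The Cartan subgroup $T$ is abelian of odd order, and it fixes $\Sigma$ pointwise.

Let $O$ be an $A$-orbit of factors. The kernel of $A$ on $W$ acts on $N_O$ through a group of order at most $2$, arising from automorphisms of the field. This group is faithful on $T\cap N_O$. We can therefore choose a basis $a_1,\dots,a_m$ of $A$, with dual characters $\lambda_i$, and an integer $k$ such that:

- for $i\le k$, the $\lambda_i$-eigenspace $T_i$ of $T\cap N_{O_i}$ is nontrivial, for distinct orbits $O_i$;
- for $i>k$, there is a unit $\lambda_i$-eigenvector $w_i\in W$.

Use the chains of the spaces $\Delta^D$ in the $N$-columns, and consider
$$a_1\cdots a_k\,(a_{k+1}-w_{k+1})\cdots(a_m-w_m)\,[\Sigma^A].\tag{5.1}$$
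Here products of the $w_i$ with the fundamental cycle $[\Sigma^A]$ are spherical joins. Each factor $a_i-w_i$ has zero boundary. For $i\le k$, the boundary term without $a_i$ is fixed by $T_i$. So applying $\prod_{i\le k}(1-e_{T_i})$ to (5.1) gives a cycle.

For an orbit $O$, let $B$ be the group induced on one of its factors by the stabiliser in $A$. Then $C_{N_O}(A)\cong C_L(B)$, and the homology of the fixed building is the irreducible Steinberg module of this group. Let $I_O$ be its induction to $N_O$. Thus
$$\dim I_O=\ell^{|O|}\,|L|_{2'}^{|O|-1}\,|L:C_L(B)|_{2'}.$$
The image of our cycle in $H_*(\mathsf Q(X))$ is a pure tensor in a copy of $\bigotimes_OI_O$. Let $\ell^{|O|}d_O$ be the dimension of the submodule generated by its $O$-factor. Then $\kappa(X)\ge\ell^n\prod d_O$. By Lemma 3.2(2), this submodule has dimension at least $\frac23\dim I_O$. It is all of $I_O$ if $B=1$.

Let $J$ index the factors not centralised by $A$. For $O\subseteq J$, let $n_O$ be the $2$-part of the order of the normaliser of the image of $A$ in $\operatorname{Out}(N_O)$. Note that $2n_O\le(2o)^{|O|}$. We claim that $d_O\ge2n_O$.

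If $L\ne\mathrm{PSL}_2(4)$, the order formulas give $|L|_{2'}\ge4o^2$, and $|L:C_L(B)|_{2'}\ge3o$ for $B\ne1$. The closest cases of the latter are $\mathrm{PSL}_3(2)$, $\mathrm{PSL}_4(2)$, $\mathrm{PSU}_4(2)$, $\mathrm{PSL}_3(4)$ and $\mathrm{PSL}_2(16)$, with values $7$, $7$, $9$, $15$ and $17$. These two inequalities imply the claim.

Now let $L=\mathrm{PSL}_2(4)$.

- If $|O|\ge4$, then $d_O\ge15^{|O|-1}\ge4^{|O|}$.
- If $|O|=2$, then either $B=1$, $d_O=15$ and $n_O=4$, or $B\neq1$, $d_O\ge50$ and $n_O=8$.
- If $|O|=1$, then $\dim I_O=20$. Our submodule is either $I_O$, or has dimension at least $14$ and lies in the $16$-dimensional kernel of the map onto the Steinberg module of $L$. All constituents of $I_O$ have degree at least $3$, so $d_O\ge4=2n_O$.

This proves the claim.

Let $Q$ be a Sylow $2$-subgroup of $N_\Gamma(\bar A)$, and let $Q_1$ be the kernel of $Q\to\operatorname{Out}(N_J)$. Since $Q$ permutes the orbits $O\subseteq J$, we have $|Q:Q_1|\le\prod2n_O$. As $\bar A$ embeds in $\operatorname{Out}(N_J)$, the group $Q_1$ centralises $\bar A$, and $Q_1K\cap\bar A=1$. So $h(C_K(A))\ge|Q_1|$ by Lemma 5.1. Lemma 3.1 now gives
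$$h(G)\ge|\Gamma:N_\Gamma(\bar A)|\,\ell^n\,|Q|\ge|G|_2.\qquad∎$$

### 5.4. Case of balanced components

**Proposition 5.5.** *$L$ is not balanced.*

*Proof.* Suppose that it is.

*Step 1. No nontrivial subgroup of $G$ is $G_0$-admissible.*

Otherwise let $A\ne1$ be one of maximal rank, and put $C=C_{G_0}(A)$. Since $A$ is faithful on the permutation module $\mathbb R^n$, it has a basis $a_1,\dots,a_m$ dual to characters occurring there. We claim that, for every $y\in H(C)$, some cycle in the $G_0$-columns of the subgroups of $A$ has $A$-component representing $a_1\cdots a_m\otimes y$.

Consider the subcomplex
$$\bigoplus_{A',B}\mathrm{St}(A')\otimes\mathrm{St}(B)\otimes\mathsf C(C_N(A'B)),$$
where $A'\le A$, and $B\le C$ is $C_N(A)$-admissible. The terms with $A'=A$ compute $\mathrm{St}(A)\otimes H(C)$. Put $Y_i(B)=\mathcal A_2(C_{L_i}(B))$. By Proposition 2.1(1), we may replace $\mathsf C(C_N(A'B))$ by the reduced chains of the $A'$-fixed points on the smash product of the suspensions of the $Y_i(B)$.

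Since $O_2(C_N(AB))=1$, the stabiliser of $L_i$ in $AB$ induces no nontrivial inner automorphism on $L_i$. So it induces a group of order at most $2$. This lets us choose base points in the $Y_i(B)$ which are natural in $B$ and permuted by $A$, as follows.

- If the stabiliser in $A$ induces an involution $t$, take a point of $\mathcal A_2(C_{L_i}(t))$.
- Otherwise take any point of the connected space $\mathcal A_2(L_i)$. For each outer involution $t$, attach to $\mathcal A_2(C_{L_i}(t))$ an interval, mapped to a path ending at that point.

With these base points, the smash product becomes $S^{\mathbb R^n}\wedge Y(B)$, where $Y(B)=\bigwedge_iY_i(B)$ and $S^{\mathbb R^n}$ is the one-point compactification. Its $A'$-fixed points contain $(S^{\mathbb R^n})^{A'}\wedge Y(B)^A$, with equality for $A'=A$.

By the Eilenberg–Zilber theorem, these subspaces give the tensor product of a complex indexed by the $A'$ and a complex indexed by the $B$. The first contains the cycle (5.1), with $k=0$ and $W=\mathbb R^n$. Its products with the cycles of the second prove the claim.

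By maximality of $A$, the classes obtained from its conjugates are independent. So $h(G)\ge|G:N_G(A)|\,h(C)$.

Suppose that $A$ moves $s$ factors. Let $Q$ be a Sylow $2$-subgroup of $N_G(A)$, and let $Q_1$ be its subgroup normalising each moved factor. Then $|Q:Q_1|<2^s$, and $[Q_1,A]\le A\cap G_0=1$. Lemma 5.1, with $G_0$ in place of $K$, gives $h(C)\ge|Q_1|$. Finally,
$$|G:N_G(A)|_{2'}\ge|N:C_N(A)|_{2'}\ge|L|_{2'}^{s/2}\ge2^s.$$
So $h(G)\ge|G|_2$, a contradiction. In particular, $h(G)=h(G_0)$.

*Step 2. There are a $K$-admissible $A\le\Gamma_0$ and an $N_\Gamma(A)$-invariant set $J$ of indices with*
$$h(G)\ge\ell^no^{|J|}\,|\Gamma:N_\Gamma(A)|\,h(C_K(A)).\tag{5.2}$$

Let $\Phi_0=\mathsf C(L)$ and $\Phi_1=\bigoplus_t\mathsf C(C_L(t))$, where $t$ runs over the involutions of $\operatorname{Aut}(L)\setminus L$. The inclusions give a map $\iota:\Phi_1\to\Phi_0$, whose mapping cone is $\mathsf C(\operatorname{Aut}(L))$. Let $a$, $b$ and $c$ be the dimensions of the cokernel, image and kernel of $\iota$ in homology. Then
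$$a+b=h(L)\ge\ell,\qquad a+c=h(\operatorname{Aut}(L))\ge\ell o.$$

Among the $NK$-columns of $\mathsf C(G_0)$, those of subgroups inducing a nontrivial inner automorphism on some factor are acyclic. Group the others by their images in $\Gamma_0$. We find that $H(G_0)$ is the homology of
$$\bigoplus_D\mathrm{St}(D)\otimes\Phi_{\delta_1(D)}\otimes\dots\otimes\Phi_{\delta_n(D)}\otimes\mathsf C(C_K(D)).\tag{5.3}$$
Here $D\le\Gamma_0$ is $K$-admissible, and $\delta_i(D)$ is the rank of its image in $\operatorname{Out}(L_i)$. The boundary applies $\iota$ whenever $\delta_i$ drops.

This construction makes sense with any map of complexes in the $i$-th place. It is exact in that map and preserves quasi-isomorphisms. Up to quasi-isomorphism and shifts, $\iota$ is the direct sum of $a$ copies of $(0\to\mathbb C)$, $b$ copies of $(\mathbb C=\mathbb C)$ and $c$ copies of $(\mathbb C\to0)$.

*Case (i): $h(L)\ge\ell o$.* The three basic maps form a short exact sequence, in the order listed. So, with the other places fixed, the homology contributed by the first is at most the sum of the contributions of the other two. One place at a time, we may therefore replace $\iota$ by $a+\min(b,c)\ge\ell o$ copies of $(0\to\mathbb C)$ without increasing the total homology. Then only $D=1$ contributes, and $h(G)\ge(\ell o)^nh(K)$. This is (5.2) with $A=1$ and $J=\{1,\dots,n\}$.

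*Case (ii): $h(L)<\ell o$.* Then $c>0$, so there is an outer involution $t$ with $O_2(C_L(t))=1$. By minimality and Definition 4.1(4),
$$b+c\ge|L:C_L(t)|\,|C_L(t)|_2\ge2\ell o.$$
Hence $c\ge\ell o$.

Let $A\le\Gamma_0$ be $K$-admissible of maximal rank, and put $J=\{i:\delta_i(A)=1\}$. Choose a basis $a_1,\dots,a_m$ of $A$ dual to some of the maps $A\to\operatorname{Out}(L_i)$. Deleting any $a_j$ makes some $\delta_i$ with $i\in J$ drop. Consider the summands of (5.3) which have $(\mathbb C\to0)$ exactly in the places in $J$. There are $c^{|J|}(a+b)^{n-|J|}$ of them. In each, $a_1\cdots a_m$ times any cycle of $C_K(A)$ is a cycle. Using maximality and the conjugates of $A$, we obtain (5.2).

*Step 3. Let $x\in\Gamma\setminus\Gamma_0$ be an involution. In case (i), assume that $x$ is trivial in $\operatorname{Out}(L_i)$ whenever it fixes $L_i$. Then $O_2(C_K(x))\ne1$.*

Take a counterexample which is outer on as few fixed factors as possible. Lift it to an involution $\tilde x\in G$ acting on each fixed factor trivially or, in case (ii), as $t$. Then $O_2(C_{NK}(\tilde x))=1$.

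By Step 1, there is an involution $y\in O_2(C_{G_0}(\tilde x))$. It lies outside $NK$ and centralises $C_{NK}(\tilde x)$. So $y$ is outer on at least one factor, and only on fixed factors where $x$ is outer. Let $\bar y$ be its image in $\Gamma$. The group $\langle x,\bar y\rangle$ is $K$-admissible, since its centraliser in $K$ is $C_K(x)$. By Lemma 2.2, $x\bar y$ is a counterexample which is outer on fewer factors. This proves Step 3.

*Step 4. Conclusion.*

Let $Q$ be a Sylow $2$-subgroup of $N_\Gamma(A)$. Its image in $\operatorname{Out}(N_J)$ lies in a conjugate of $S\wr\mathrm{Sym}(J)$, where $S$ is a Sylow $2$-subgroup of $\operatorname{Out}(L)$. Let $Q_1$ be the preimage of the corresponding conjugate of $\mathrm{Sym}(J)$. Then $|Q:Q_1|\le o^{|J|}$.

Let $x\in C_K(A)Q_1\setminus K$ be an involution. If $x\notin\Gamma_0$, it satisfies the condition of Lemma 5.1, by Step 3 and Lemma 2.2. If $x\in\Gamma_0$, it is trivial in $\operatorname{Out}(N_J)$. Then we are in case (ii), $x$ centralises $A$, and $x\notin AK$. So the condition holds by the maximality of $A$ in $\Gamma_0$.

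Hence $h(C_K(A))\ge|Q_1|$, and (5.2) gives $h(G)\ge|G|_2$. ∎

### 5.5. The remaining case

*Proof of Theorem 1.1.* By Theorem 4.2 and Propositions 5.2–5.5,
$$F^*(G)=V\times O_3(G)\times E(G).$$
Here every component is simple of Lie type in characteristic $3$, and $V$ is the product of elementary abelian $r$-groups $V_r$, for Fermat primes $r\ge5$.

Let $S$ be a Sylow $3$-subgroup of $F^*(G)$, and let $D\le C_G(V)$ be an elementary subgroup normalised by $S$. Then $D$ centralises $O_3(G)$. It normalises each component, since otherwise $[S,D]$ would contain a nontrivial $3$-element. By Proposition 2.1(6), it centralises each component. Thus $D\le Z(F^*(G))$, and $D=1$. Consequently
$$e(C_G(V))\equiv1\pmod3.$$

Put $\Gamma=G/V$, and define an integer polynomial in variables $x_r$ by
$$P(x)=\sum_{D\le\Gamma}\mu(D)\prod_rx_r^{\dim[V_r,D]},$$
where $D$ is elementary. For positive integers $k_r$, its value at $x_r=r^{k_r}$ is $e\bigl((\prod_rV_r^{k_r})\rtimes\Gamma\bigr)$. This is divisible by $|G|_2$.

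Since $4\mid r-1$, the positive powers of $r$ are dense in $1+(r-1)\mathbb Z_2$, which contains $2-r$. So the value $P^*$ of $P$ at $x_r=2-r$ is also divisible by $|G|_2$. Every Fermat prime $r\ge5$ is $2$ modulo $3$. Hence
$$P^*\equiv P(0)=e(C_G(V))\equiv1\pmod3,$$
and so $|P^*|\ge|G|_2$.

It remains to show that $|P^*|\le h(G)$. For elementary $\bar A\le\Gamma$, let $P_{\bar A}$ be the part of the sum with $D\le\bar A$, and let $P^*_{\bar A}$ be its value at $x_r=2-r$. By Möbius inversion,
$$P=-\sum_{\bar A}\widetilde\chi(\mathcal A_2(\Gamma)_{>\bar A})\,P_{\bar A}.$$
In view of Proposition 2.1(5), it suffices to prove that $|P^*_{\bar A}|\le h(VA)$.

Decompose $V$ into $\bar A$-invariant subgroups $W_j$ of prime orders $r_j$, and put $y_j=x_{r_j}-1$. Then
$$P_{\bar A}=\sum_Ic_I\prod_{j\in I}y_j,$$
where $c_I$ is the sum of the $\mu(D)$ over those $D\le\bar A$ acting nontrivially on every $W_j$ with $j\in I$.

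There are $\prod_{j\in I}(r_j-1)$ characters of $V$ which are nontrivial exactly on these $W_j$. For each of them, the corresponding isotypic summand of $\mathsf C(VA)$ has Euler characteristic $c_I$. At $x_r=2-r$ we have $|y_j|=r_j-1$. Therefore
$$|P^*_{\bar A}|\le\sum_I|c_I|\prod_{j\in I}(r_j-1)\le h(VA).$$
We conclude that $h(G)\ge|P^*|\ge|G|_2$, contrary to the choice of $G$. ∎
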